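\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\J}{\mathbf J}
\newcommand{\D}{\mathbf D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\tilde\omega}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

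\title[Universality for lattice ensembles]{Lattice covariance matrices and the Anderson model: Universality of local statistics at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model $A+\lambda V$ on a discrete torus of side $L$ in dimension $d\ge2$. The potential $V$ has independent bounded entries, which may be random signs.

The main result is that, for $\lambda^{-2-\eps}\le L\le\exp(\lambda^{-c})$, the eigenvalues near any fixed regular energy converge to the bulk point process of the Gaussian orthogonal ensemble. The same follows for the covariance matrix of a lattice with random masses, whose data matrix has $2d$ nonzero entries and one random number in each row.

Along the way we show that, in this range, all eigenvectors of the Anderson model at regular energies are completely delocalized.
\end{abstract}

\maketitle

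\section{Introduction}

\subsection{The model}
Tao and Vu \cite{TV} proved that the bulk statistics of a covariance matrix $XX^*$ depend only on a few moments of the entries of $X$, provided that these are independent and have equal variances. They also noted that their arguments break down when many entries vanish. The conjecture behind this line of work, however, concerns exactly such matrices. A disordered system with local interactions should have random matrix statistics wherever its eigenvectors are extended \cite{Ef,AS}. In this paper we treat two basic examples.

\begin{definition}[Lattice ensembles]
Fix $d\ge2$. Let $A$ be the adjacency matrix of the torus $(\Z/L\Z)^d$, which has $N=L^d$ sites. Let $V=\diag(V_x)$, where the $V_x$ are independent and real, with mean zero, variance one and $|V_x|\le C_0$. The \emph{Anderson model} \cite{An} with disorder $\lambda>0$ is
\[
H:=A+\lambda V .
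\]
Let $\nabla$ be the $N\times dN$ signed incidence matrix of the torus, so that $\nabla\nabla^T=2d-A$. The \emph{lattice covariance matrix} is
\[
W:=XX^T,\qquad X:=(1+\lambda V)^{-1/2}\nabla .
\]
\end{definition}

The eigenvalues of $W$ are the squared frequencies of a harmonic crystal with masses $1+\lambda V_x$. This is the higher dimensional version of Dyson's disordered chain \cite{Dy}.

The symbol of $A$ is $e(k)=2\sum_j\cos k_j$. We write $\varrho$ for the density of $e(k)$ when $k$ is uniform in $(\R/2\pi\Z)^d$.

\begin{definition}[Regular energies]
An energy $E\in(-2d,2d)$ is \emph{regular} if $E\neq0$ and $E\notin 2d+4\Z$.
\end{definition}

\subsection{The universality theorem}
Fix $d$, $C_0$, a number $\eps>0$ and a compact interval $I$ of regular energies. We let $L\to\infty$, with $\lambda=\lambda(L)$ subject to
\begin{equation}\label{range}
\lambda^{-2-\eps}\le L\le\exp(\lambda^{-c_0}).
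\end{equation}
Here $c_0>0$ is a sufficiently small constant depending on the fixed data. We write $\mathrm{Sine}_1$ for the bulk limit of the Gaussian orthogonal ensemble (GOE).

\begin{theorem}[Universality]\label{main}
Assume \eqref{range}, and let $E_1,\dots,E_N$ be the eigenvalues of $H$. For every $E\in I$, the point process
\[
\sum_{i}\delta_{N\varrho(E)(E_i-E)}
\]
converges in distribution, in the vague topology, to $\mathrm{Sine}_1$ with unit intensity.
\end{theorem}

\begin{theorem}[Delocalization]\label{deloc}
Assume \eqref{range}. There is a constant $C$ such that, with probability $1-O(N^{-D})$ for every $D$, every unit eigenvector $u$ of $H$ with eigenvalue in $I$ obeys
\[
\max_x|u(x)|^2\le N^{-1}\log^CN .
\]
\end{theorem}

No averaging in energy is needed, and no smoothness of the law of $V_x$.

\begin{remark}
The length $\lambda^{-2}$ is the mean free path, so the lower bound in \eqref{range} asks only that the box be slightly larger than this length. The upper bound allows $\lambda=(\log L)^{-C}$. For $d=2$ one expects localization at lengths beyond $\exp(C\lambda^{-2})$, so that a bound of this kind should be necessary. For $d\ge3$ the theorems should hold with $\lambda$ small and fixed. We do not prove that, and we make no statement about the operator on $\Z^d$.
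\end{remark}

\subsection{Applications}
In finite volume terms, Theorem \ref{deloc} says that the localization length is at least $\exp(\lambda^{-c_0})$ in every dimension $d\ge2$. For covariance matrices we obtain the following.

\begin{corollary}[Universality for $W$]
Let $2d-E$ be regular, and assume \eqref{range} with $c_0$ sufficiently small. If $\mu_i$ are the eigenvalues of $W$, then $\sum_i\delta_{N\varrho(2d-E)(\mu_i-E)}$ converges in distribution to $\mathrm{Sine}_1$ with unit intensity.
\end{corollary}

\begin{proof}
With $S=(1+\lambda V)^{-1/2}$ we have
\[
W-E=-S\bigl(A+E\lambda V-(2d-E)\bigr)S .
\]
By Ostrowski's theorem \cite[Theorem 4.5.9]{HJ}, congruence by $S$ multiplies each ordered eigenvalue by a number between the extreme eigenvalues of $S^2$, hence by $1+O(\lambda)$. Now apply Theorem \ref{main} with disorder $E\lambda$, and use the reflection symmetry of $\mathrm{Sine}_1$.
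\end{proof}

\subsection{Earlier work}
In the localized regime the local statistics of $H$ are Poisson \cite{Mi}. At weak disorder, localization lengths of order nearly $\lambda^{-2}$ were obtained in \cite{SSW,Ch}. Erd\H os, Salmhofer and Yau \cite{ESY} proved diffusion up to times $\lambda^{-2-\kappa}$ for a small $\kappa>0$ and $d\ge3$. Black, Drogin and Hern\'andez \cite{BDH} gave a simpler approach to such time scales, which includes $d=2$.

GOE statistics were obtained by Valk\'o and Vir\'ag \cite{VV} for certain long thin boxes with tuned parameters, and recently for weak disorder on random regular graphs \cite{OAI}. To our knowledge they were not known on cubes in any dimension $d\geq 2$.

Much more is known for band matrices and block Schr\"odinger operators, in which each row has a growing number of independent entries; see \cite{YY,DYYY,ER,TYY}. Lai and Yang \cite{LY} recently proved delocalization for two dimensional Gaussian band matrices of polylogarithmic width.

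We use several ideas from earlier work.
\begin{itemize}
\item We follow the resolvent along a characteristic, as in \cite{vSW,YY}.
\item We compare graph Laplacians by means of matrix martingales, as is done in a different context in \cite{KS}.
\item Section \ref{sec:wick} is a relative of the eigenvector moment flow \cite{BY} and of the proof of eigenstate thermalization in \cite{CES}.
\item We identify the limit by the theorem of Bourgade and Huang \cite{BH}. The route from eigenvector equidistribution to their loop equations is also taken in \cite{GHW}.
\end{itemize}

\subsection{Notation}
Constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the fixed data. Put $\ell:=\log N$. We write $X\prec Y$ if $|X|\lesssim\ell^CY$ for some constant $C$. We choose $c_0$ last. Since $\ell\lesssim\lambda^{-c_0}$, every power of $\ell$ that we meet is then dominated by every negative power of $\lambda$ that we meet.

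An event holds \emph{with overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$.

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the entrywise product, and $\av Y:=N^{-1}\tr Y$. Vectors are identified with diagonal matrices when convenient. The projection onto constant vectors is $\Pi$. For a symmetric real matrix $Y$ we write $Y(f):=f^TYf$. Finally, $G(z):=(H-z)^{-1}$, which is a complex symmetric matrix.

\section{The conductance comparison and the resummation trick}

We reveal the potential gradually, as a martingale in time, while moving the spectral parameter towards the real axis. The matrix $P=(|G_{xy}|^2)$ then approximately solves the Riccati equation $\dot P=P^2$. Its entries have fluctuations of relative order one, and this equation amplifies errors.

The main point is to regard the $P_{xy}$ as conductances, and to compare the Dirichlet form
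\[
\cD(f)=\tfrac12\sum_{x,y}P_{xy}(f_x-f_y)^2=\tfrac12\|[G,f]\|_F^2
\]
with its deterministic approximation \emph{as a quadratic form}. In this sense the Riccati flow does not amplify errors. The noise is small when the lattice has small effective resistance beyond the mean free path.

A second difficulty is that the diagonal error $\omega=(G_{xx}-m)_x$ solves $\dot\omega\approx Q\omega$, where $Q=(G_{xy}^2)$. The matrix $Q$ is harmless in $\ell^2$ but not in $\ell^\infty$. We replace $\omega$ by a resummed vector $(1-\eta Q)^{-1}\omega$, for which the linear drift cancels exactly.

These two devices give the local law. Since the randomness is diagonal, the local statistics require more: the fourth moments of the eigenvectors, averaged over the lattice, must obey Wick's formula. We prove this by following a tensor of order four through the last part of the flow.

\section{The main technical lemmas}

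Let $M(\zeta):=(A-\zeta)^{-1}$ and $m(\zeta):=M(\zeta)_{xx}$. We shall see in Section \ref{sec:fourier} that, for $\Re z\in I$ and $0\le\Im z\le\lambda^2$, the equation
\begin{equation}\label{sub}
\zeta=z+\lambda^2m(\zeta)
\end{equation}
has a solution $\zeta(z)$ with $\Im\zeta(z)\asymp\lambda^2$. Fix $E\in I$ and put
\[
O_E:=\lambda^2M(\zeta(E)).
\]
This matrix is symmetric and has norm $O(1)$. Let $\cU$ consist of the $3N$ real vectors $e_x$, $(\Re O_E)e_x$ and $(\Im O_E)e_x$. We say that these three are \emph{attached to} $x$. The number $\rho$ below is a positive power of $\lambda$, defined in \eqref{rho}.

\begin{theorem}[Local law]\label{local}
There is a constant $C_1$ with the following property. If $\Re z=E$ and $\ell^{25C_1}/N\le\Im z\le\lambda^2$, then with overwhelming probability, uniformly in $z$ and $E$,
\[
\max_{\phi,\psi\in\cU}\bigl|\phi^T\bigl(G(z)-M(\zeta(z))\bigr)\psi\bigr|\lesssim\ell^{C_1}\bigl(\rho+(N\Im z)^{-1/2}\bigr).
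\]
\end{theorem}

Call $z$ \emph{microscopic} if $N(z-E)$ lies in a fixed compact subset of $\C\setminus\R$.

\begin{corollary}\label{micro}
With overwhelming probability, $\phi^TG(z)\psi\prec1$ and $\|G(z)e_x\|^2\prec N$ for all microscopic $z$, all $\phi,\psi\in\cU$ and all $x$.
\end{corollary}

\begin{theorem}[Wick formula]\label{wick}
Let $m=m(\zeta(E))$ and $a=\Im m$. There is $c_1>0$, independent of $c_0$, such that uniformly in microscopic $z,z'$, up to errors $O(\lambda^{c_1})$ in $L^2$,
\begin{align}
\av{G(z)O_E}&\approx\frac{i}{2a}\bigl(\av{G(z)}-m\bigr),\label{w2}\\
\frac1N\sum_xG(z')_{xx}\,(G(z)O_E)_{xx}&\approx\av{G(z')}\av{G(z)O_E}+\frac2N\av{G(z')G(z)O_E}.\label{w4}
\end{align}
\end{theorem}

Section \ref{sec:tools} collects some tools. Theorem \ref{local}, Corollary \ref{micro} and Theorem \ref{deloc} are proved in Section \ref{sec:deloc}. Theorem \ref{main} is deduced from Theorem \ref{wick} in Section \ref{sec:main}, and Theorem \ref{wick} is proved in Section \ref{sec:wick}.

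\section{Basic tools}\label{sec:tools}

\subsection{Tools from Fourier analysis}\label{sec:fourier}
Let $\Re\zeta$ lie in a small neighbourhood of $I$, and let $\Im\zeta\asymp\lambda^2$. Write $M=M(\zeta)$ and
\[
a:=\Im m(\zeta),\quad\eta_0:=\frac{\Im\zeta}a,\quad P_0:=M\circ\bar M,\quad Q_0:=M\circ M,\quad\cL:=1-\eta_0P_0 .
\]
The rows of $P_0$ sum to $1/\eta_0$. Hence $\cL$ is a translation invariant graph Laplacian, with symbol $\cL(p)\in[0,2]$.

\begin{lemma}[Free resolvent]\label{free}
There is $\kappa\in(0,1/2]$ such that:
\begin{enumerate}
\item[(i)] $m(\zeta)=m_\infty(\Re\zeta)+o(1)$, where $m_\infty$ is smooth and $\Im m_\infty=\pi\varrho>0$; moreover $|m'(\zeta)|\lesssim1$;
\item[(ii)] $|M_{xy}|\lesssim(1+|x-y|)^{-\kappa}$;
\item[(iii)] $\cL(p)\gtrsim\min(1,\lambda^{-4}|p|^2)$;
\item[(iv)] $\eta_0\|Q_0\|\le1-c$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Z^d$, a contour shift bounds the resolvent kernel by $O(\lambda^{-2}e^{-c\lambda^2|x|})$. The kernel on the torus is its periodization. Since $\lambda^2L\ge L^{\eps/(2+\eps)}$, the two differ by less than any power of $1/L$. So we may work on $\Z^d$.

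Let $\Sigma_u=\{e=u\}$ with $u$ regular. This is a smooth analytic hypersurface, and it contains no piece of a hyperplane. Indeed, a hyperplane imposes a single linear relation on the $k_j$. By independence of characters, $e$ can be constant on it only if $d=2$ and $k_1\pm k_2$ is constant, and then $u=0$. So $\Sigma_u$ has finite type. By \cite[Chapter VIII, \S3.2]{St}, the function
\[
\mu_x(u):=(2\pi)^{-d}\int_{\Sigma_u}e^{ik\cdot x}\frac{d\sigma}{|\nabla e|}
\]
is $O(|x|^{-2\kappa})$ for some $\kappa>0$, uniformly for $u$ near $I$. Also $|\mu_x'|\lesssim1+|x|$.

Write $M_{0x}=\int\mu_x(u)(u-\zeta)^{-1}du$, and insert a smooth cutoff in $u$ equal to one near $I$. The complementary part is the Fourier transform of a uniformly smooth function. The main part is $O(|x|^{-2\kappa}\log|x|)$ for $|x|\geq2$, as one sees by splitting at $|u-\Re\zeta|=|x|^{-2}$. This gives (ii). Since $\mu_0=\varrho$ is smooth and positive near $I$, it also gives (i).

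For $p\ne0$ let $F_p(k):=(e(k)-e(k-p))/|p|$. Together with their limits $\theta\cdot\nabla e$, $|\theta|=1$, these form a compact family of smooth functions. We claim that no member vanishes identically on $\Sigma_u$.

The set $\Sigma_u$ is invariant under each reflection $k_j\mapsto-k_j$, and $\sin k_j\not\equiv0$ on it. Comparing values at reflected points excludes the limits, and forces all $p_j\in\{0,\pi\}$. Then $\sum_{j:p_j=\pi}\cos k_j\equiv0$ on $\Sigma_u$. If all $p_j=\pi$, this means $u=0$. Otherwise it is false, since this partial sum varies along $\Sigma_u$. This proves the claim.

By compactness, for each $p$ there is a ball of radius $c$, centred on $\Sigma_{\Re\zeta}$, on which $|e(k)-e(k-p)|\ge c|p|$. The part of this ball where $|e-\Re\zeta|\le\Im\zeta$ is a slab of measure $\asymp\lambda^2$. With $\hat M=1/(e-\zeta)$ and normalized measure $dk$, we have
\begin{align*}
\cL(p)&=\frac{\eta_0}2\int|\hat M(k)-\hat M(k-p)|^2dk,\\
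1-\eta_0|\hat Q_0(p)|&=\frac{\eta_0}2\min_{|\alpha|=1}\int|\overline{\hat M(k)}-\alpha\hat M(k-p)|^2dk .
\end{align*}
On the slab, the first integrand is $\gtrsim\lambda^{-4}\min(1,\lambda^{-4}|p|^2)$. This gives (iii).

If $|p|\ge C\lambda^2$, then $|\hat M(k-p)|\le\frac12|\hat M(k)|$ on the slab, which gives the bound in (iv) for such $p$. If $|p|\le C\lambda^2$, then $e(k)-e(k-p)$ is constant up to $O(\lambda^4)$ on each segment crossing the slab normally. In the variable $u=(e-\Re\zeta)/\Im\zeta$, the second integrand is then
\[
(\Im\zeta)^{-2}\Bigl(\Bigl|\frac1{u+i}-\frac\alpha{u+b-i}\Bigr|^2+o(1)\Bigr)
\]
for some real $b=O(1)$. The two rational functions are distinct, so by compactness the integral of the bracket over $|u|\le1$ is bounded below. This completes (iv).
\end{proof}

By (i) and the contraction principle, \eqref{sub} has a solution $\zeta(z)=z+\lambda^2m_\infty(\Re z)+o(\lambda^2)$, and $|\zeta(z)-\zeta(E)|\lesssim|z-E|$ when $\Re z=E$. From now on $\zeta=\zeta(z)$ for such a $z$. Set
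\begin{equation}\label{rho}
r:=\lambda^{-1/(d+2)},\qquad\rho:=r^{-\kappa},\qquad\text{so that}\quad r^{d+2}\lambda^2\le\rho^2,\quad\ell\lambda^2\le\rho^2 .
\end{equation}
The matrices $MO_E$ and $M\bar O_E$ are $\lambda^2$ times divided differences of $M(\cdot)$. By (ii) and Cauchy's estimate, for $\psi\in\cU$ attached to $x$ and any $\phi\in\cU$,
\begin{equation}\label{Mpsi}
|(M\psi)(y)|\lesssim(1+|x-y|)^{-\kappa},\qquad|\phi^TM\psi|\lesssim1 .
\end{equation}
For the second bound when $\phi$ is not a basis vector, use $\|\phi\|\lesssim\lambda$ and $\|M\psi\|\lesssim\lambda^{-1}$.

For $0\le t\le\lambda^2$ put $\eta=\eta_t:=\eta_0-t$ and $\Psi=\Psi_t:=\rho+(N\eta)^{-1/2}$. By \eqref{sub}, $\eta_{\lambda^2}=\Im z/a$. Define
\[
\Theta:=P_0(1-tP_0)^{-1}=\frac{1-\cL}{\eta+t\cL},\qquad B:=\frac1\eta-\Theta=\frac{\eta_0\cL}{\eta(\eta+t\cL)},\qquad\Theta^+:=Q_0(1-tQ_0)^{-1}.
\]
Then $\dot\Theta=\Theta^2$, $\dot\Theta^+=(\Theta^+)^2$ and $\dot B=2B/\eta-B^2$. By (iv),
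\begin{equation}\label{thplus}
\|\Theta^+\|\lesssim1/\eta_0,\qquad\eta\|\Theta^+\|\le1-c .
\end{equation}

\begin{lemma}[Classical diffusion]\label{diff}
We have $0\le B\lesssim1/\eta$, and the following hold for real $f$.
\begin{enumerate}
\item[(a)] $\sum_{|x-y|\le r}(f_x-f_y)^2\lesssim\rho^2B(f)$.
\item[(b)] $f=\mathrm{const}+f_1+f_2$, where $\|f_1\|^2\lesssim\eta B(f)$ and $\|f_2\|_\infty^2\lesssim\rho^2\eta^2B(f)$. By duality, every $J$ with sum zero obeys
\[
\|B^{-1/2}J\|^2\lesssim\eta\|J\|^2+\rho^2\eta^2\|J\|_1^2 .
\]
\item[(c)] $\|\Theta e_x\|^2\lesssim\Psi^2/\eta$ and $\|\Theta(1-\Pi)\|\lesssim N\lambda^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim and (c) use $\eta+t\cL\ge\eta_0\cL/2$. For (a), the left side is $\lesssim r^{d+2}\cL(f)$ by Lemma \ref{free}(iii), and $\cL\lesssim\eta_0B$.

The same lemma gives the resistance bound
\begin{equation}\label{res}
\frac1N\sum_{0<|p|\le\lambda^2}\frac1{\eta_0\cL(p)}\lesssim\lambda^{2d-2}\ell\lesssim\rho^2 .
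\end{equation}
For (b), let $f_2$ be the part of $f$ with frequencies $0<\cL(p)<c\eta/\eta_0$. These have $|p|\le\lambda^2$ and $B^{-1}\lesssim\eta^2/(\eta_0\cL)$, so Cauchy--Schwarz and \eqref{res} bound $f_2$. At the other nonzero frequencies, $B^{-1}\lesssim\eta$.

For (c), use Plancherel. Frequencies $|p|>\lambda^2$ contribute $\lesssim\|P_0e_x\|^2\lesssim r^d+\rho^2/\eta_0\lesssim\rho^2/\eta$. For $0<|p|\le\lambda^2$ use $|\Theta|^2\lesssim(\eta\eta_0\cL)^{-1}$ and \eqref{res}. The zero frequency contributes $1/(N\eta^2)$. Finally $\eta_0\cL(p)\gtrsim(L\lambda)^{-2}$ for $p\neq0$, and $L^2\le N$.
\end{proof}

\subsection{Tools from probability theory}
We work with piecewise constant potentials $V_t$ that jump at one site at a time, at a finite rate. The size of the jump is $\Delta$, and the resulting change of a quantity $\xi$ is $\Delta\xi$. We write $\J_yF$ for the jump rate at $y$ times the conditional expectation of $F$ over a jump at $y$, and $\J:=\sum_y\J_y$. The \emph{drift} of $\xi$ is $\D\xi:=\partial_t\xi+\J\Delta\xi$. Its \emph{martingale part} is $\xi_t-\xi_0-\int_0^t\D\xi$.

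\begin{lemma}[Revealing the potential]\label{embed}
There is a sequence of such processes, with $V_0=0$ and
\[
|\Delta|\lesssim\lambda,\qquad\J_y\Delta=0,\qquad\J_y\Delta^2=1,
\]
whose values at time $\lambda^2$ converge in law to $\lambda V$.
\end{lemma}

\begin{proof}
We treat each site independently. By approximation, assume that $V_x$ takes finitely many values. Since the variance is concave, the laws on a finite set with variance at least $\sigma^2$ form a compact convex set. Its extreme points have variance exactly $\sigma^2$, because a law of larger variance is the midpoint of two nearby laws. So any law of variance at least $\sigma^2$ is a finite mixture of laws of variance $\sigma^2$.

Apply this $n$ times to the law of $\lambda V_x$, lowering the variance by $h=\lambda^2/n$ each time. The successive means form a martingale that ends at $\lambda V_x$. Its steps are $O(\lambda)$ and have conditional variance $h$. Continue it with independent steps $\pm\sqrt h$, and take the steps at the times of a Poisson process of rate $1/h$. At time $\lambda^2$, the mean square distance from $\lambda V_x$ is at most $\lambda^2n^{-1/2}$.
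\end{proof}

All our estimates are uniform along this sequence, and so pass to the limit. We suppress its index.

\begin{lemma}[Matrix martingales]\label{freedman}
Suppose $\eta_{\lambda^2}\ge1/N$. Let $b_t$ be deterministic and nondecreasing, and let it grow by a bounded factor when $\eta_t$ is halved. Let $\xi$ be a matrix process of dimensions at most $N$. Suppose that before a stopping time $\tau$,
\[
\|\Delta\xi\|\le b_t,\qquad\|\J(\Delta\xi^*\Delta\xi)\|+\|\J(\Delta\xi\,\Delta\xi^*)\|\le b_t^2/\eta_t .
\]
Then with overwhelming probability the martingale part of $\xi$ has norm $\prec b_t$ for all $t\le\min(\tau,\lambda^2)$.
\end{lemma}

\begin{proof}
The matrix Freedman inequality \cite{Tr} states that a martingale with increments at most $b$, and with both predictable variations at most $\sigma^2$, ever reaches norm $u$ with probability at most $2N\exp(-u^2/(2\sigma^2+2bu/3))$. It extends to our processes by refining the time mesh. Apply it up to each of the $O(\ell)$ times at which $\eta_t$ is halved, with $b=b_t$, $\sigma^2=\ell b^2$ and $u=\ell^2b$.
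\end{proof}

A holomorphic map $s$ from the upper half-plane to its closure has a representation
\[
s(w)=b+cw+\int\Bigl(\frac1{x-w}-\frac x{1+x^2}\Bigr)d\mu(x).
\]
It is \emph{particle-generated} if $\mu$ is a locally finite sum of unit masses. We extend $s$ by $s(\bar w)=\overline{s(w)}$, and put
\[
R(w,w'):=\partial_{w'}\frac{s(w)-s(w')}{w-w'} .
\]

\begin{theorem}[{Bourgade--Huang \cite[Theorem 1.5]{BH}, case $\beta=1$}]\label{BH}
Let $s$ be a random particle-generated function whose values have moments of all orders. Suppose that for all $k\ge0$ and $w,w_1,\dots,w_k\notin\R$,
\[
\E\Bigl[(s(w)^2+s'(w)+1)\prod_js(w_j)+2\sum_jR(w,w_j)\prod_{l\ne j}s(w_l)\Bigr]=0 .
\]
Then $\mu$ is $\mathrm{Sine}_1$ with intensity $1/\pi$.
\end{theorem}

\section{Delocalization}\label{sec:deloc}

\subsection{Deduction of Theorem \ref{deloc} and Corollary \ref{micro} from Theorem \ref{local}}
Let $z_1=E+i\ell^{25C_1}/N$ and $G_1=G(z_1)$. By Theorem \ref{local} and \eqref{Mpsi}, with overwhelming probability $|\phi^TG_1\psi|\lesssim1$, and hence $\|G_1\psi\|^2\lesssim1/\Im z_1$, for $\phi,\psi\in\cU$. A unit eigenvector with eigenvalue within $1/N$ of $E$ obeys $|u(x)|^2\lesssim\Im z_1\,\Im(G_1)_{xx}$. A union bound over a net of energies gives Theorem \ref{deloc}.

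For any $z_1$ and $z$, with $\xi=z-z_1$, we have
\begin{equation}\label{resid}
G(z)=G_1+G_1\bigl(\xi+\xi^2G(z)\bigr)G_1 .
\end{equation}
For microscopic $z$ we have $\|G(z)\|\lesssim N$, so this gives $\phi^TG(z)\psi\prec1$. Since $\|G(z)e_x\|^2=\Im G(z)_{xx}/\Im z$, Corollary \ref{micro} follows.

\subsection{The flow}
Fix $z$ as in Theorem \ref{local}, and write $m=m(\zeta)$. For $0\le t\le\lambda^2$ set
\[
G=G_t:=(A+V_t-\zeta+tm)^{-1}.
\]
Thus $G_0=M$, and $G_{\lambda^2}$ converges in law to $G(z)$. We have $\|G\|\lesssim1/\eta$ and the Ward identity
\begin{equation}\label{ward}
\bar GG=\frac{G-\bar G}{2ia\eta}.
\end{equation}
Put $g_y:=Ge_y$, $P:=G\circ\bar G$, $Q:=G\circ G$ and $\omega_x:=G_{xx}-m$. Let $\cD:=\diag(\|g_x\|^2)-P$ be the Laplacian with conductances $P$. On vectors with sum zero, define
\[
\cE:=B^{-1/2}\cD B^{-1/2}-1 .
\]
Let $\delta=\delta_t:=\ell^{C_1}\Psi_t$ and $\delta':=\ell^{-C_1/2}\delta$. Then
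\[
\delta\le\ell^{-10C_1},\qquad\lambda\le\rho\le\Psi\le\delta',\qquad\delta\Psi=\delta'^2,\qquad\delta^{7/6}\le\delta'.
\]
Let $\tau$ be the first time at which one of the bounds
\begin{equation}\label{stop}
\max_{\phi,\psi\in\cU}|\phi^T(G-M)\psi|<\delta,\qquad\|\cE\|<\delta^{1/3},\qquad\eta\|Q-\Theta^+\|<\delta^{1/3}
\end{equation}
fails. The three left sides vanish at $t=0$.

\begin{proposition}\label{boot}
With overwhelming probability, for all $t\le\min(\tau,\lambda^2)$, the three left sides in \eqref{stop} are $\prec\delta'$, $\prec\delta^{1/2}$ and $\prec\delta^{1/2}$ respectively. The powers of $\ell$ implied here do not depend on $C_1$.
\end{proposition}

For large $C_1$ these bounds are strictly better than \eqref{stop}. Hence $\tau>\lambda^2$ with overwhelming probability, and Theorem \ref{local} follows. The rest of this section proves the proposition. Drifts and jumps are always evaluated at times $t<\tau$.

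Let $u=G\psi$, with $\psi\in\cU$ attached to $x$. By \eqref{Mpsi}, \eqref{ward} and \eqref{stop},
\begin{equation}\label{flat}
\|g_y\|^2=\frac{1+O(\delta)}\eta,\qquad\|u\|^2\lesssim\frac1\eta,\qquad|u(y)|\lesssim\delta+1_{|x-y|\le r},\qquad\|u\|_4^2\lesssim\frac\delta{\eta^{1/2}} .
\end{equation}
The last bound follows from the previous two and \eqref{rho}. For any vector $h$, we have $\|Gh\|_4^2\le\|Gh\|_\infty\|Gh\|\lesssim\eta^{-3/2}\|h\|^2$. Hence
\begin{equation}\label{four}
\|u\circ Gh\|^2+\|u\circ\bar Gh\|^2\lesssim\delta\eta^{-2}\|h\|^2 .
\end{equation}
Also, by \eqref{stop} and \eqref{thplus},
\begin{equation}\label{PQ}
\cD\le2B,\qquad\|P-\Theta\|\lesssim\delta^{1/3}/\eta,\qquad\eta\|Q\|\le1-c .
\end{equation}

A jump at $y$ gives
\[
\Delta G=-v\,g_yg_y^T,\qquad v:=\frac\Delta{1+\Delta G_{yy}} .
\]
Here $|v|\lesssim\lambda$ and $\J_yv=-G_{yy}+O(\lambda)$, while $\J_y|v|^2$ and $\J_yv^2$ both equal $1+O(\lambda)$. Since $\partial_tG=-mG^2$, we obtain
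\begin{equation}\label{drift}
\D G=G\Xi G,\qquad\Xi=\diag(\omega_y+O(\lambda)),\qquad\|\Xi\|\lesssim\delta .
\end{equation}

\subsection{The conductances}
Let $d_y:=\J_y|v|^2$. Then $\D P=2\Re[(G\Xi G)\circ\bar G]+P\diag(d_y)P$. We compute the drift of $\cD(f)=\frac12\|[G,f]\|_F^2$ for real $f$.

Since $[G\Xi G,f]=[G,f]\Xi G+G\Xi[G,f]$, the first term contributes $O(\delta\cD(f)/\eta)$. The second contributes
\[
\frac12\sum_{x,y,x'}P_{xy}d_yP_{yx'}\bigl((f_x-f_y)+(f_y-f_{x'})\bigr)^2=\sum_{x,y}d_y\|g_y\|^2P_{xy}(f_x-f_y)^2-\sum_yd_y(\cD f)_y^2 .
\]
Since $\|\cD f\|^2\lesssim\cD(f)/\eta$, we conclude that $\D\cD=2\cD/\eta-\cD^2$, up to a form bounded by $O(\delta/\eta)B$. Using $\dot B=2B/\eta-B^2$, this becomes
\begin{equation}\label{Edrift}
\D\cE=-\tfrac12(B\cE+\cE B)-\cE B\cE+O(\delta/\eta)
\end{equation}
in operator norm.

Now consider a jump at $y$, and write $g=g_y$. For any constant $\alpha$,
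\[
[gg^T,f]=gh^T-hg^T,\qquad h:=(f-\alpha)\circ g .
\]
Take $\alpha$ to be the constant in Lemma \ref{diff}(b). Then \eqref{flat} gives $\|h\|^2\lesssim\eta B(f)$, so $\|[gg^T,f]\|_F^2\lesssim B(f)$. Therefore $|\Delta\cD(f)|\lesssim\lambda B(f)$, that is, $\|\Delta\cE\|\lesssim\lambda$.

For the variance we instead take $\alpha=f_y$, and write $h=h_y$. Then $\sum_y\|h_y\|^2=2\cD(f)\lesssim B(f)$. Split $\Delta\cD=\cD'+\cD''$ into the parts linear and quadratic in $v$.

The form $\cD''(f)=\frac12|v|^2\|[gg^T,f]\|_F^2$ is nonnegative and is $\lesssim\lambda^2B(f)$. Hence
\[
\J\|B^{-1/2}\cD''f\|^2\lesssim\lambda^2\J\cD''(f)\lesssim\lambda^2B(f)/\eta .
\]
The linear part is
\[
\cD'f=2\Re\bigl[v\,(g_y\circ\bar Gh_y-h_y\circ\bar Gg_y)\bigr].
\]
Its $\ell^1$ norm is $\lesssim|v|\eta^{-3/2}\|h_y\|$. For its $\ell^2$ norm, we bound the first term by \eqref{four}. For the second term, \eqref{ward} and \eqref{flat} give
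\[
\|h_y\circ\bar Gg_y\|^2\lesssim\eta^{-2}\Bigl(\delta^2\|h_y\|^2+\sum_{x:|x-y|\le r}(f_x-f_y)^2\Bigr).
\]
Summing over $y$ and using Lemma \ref{diff}(a), we get
\[
\J\|\cD'f\|^2\lesssim\delta\eta^{-2}B(f),\qquad\J\|\cD'f\|_1^2\lesssim\eta^{-3}B(f).
\]
By Lemma \ref{diff}(b), $\J\|B^{-1/2}\cD'f\|^2\lesssim\delta B(f)/\eta$. Taking the supremum over $f$ gives $\|\J(\Delta\cE)^2\|\lesssim\delta/\eta$.

By Lemma \ref{freedman}, the martingale part of $\cE$ is $\prec\delta^{1/2}$. Let $F$ be $\cE$ minus its martingale part. By \eqref{Edrift}, and since $\|\cE B\cE\|\lesssim\delta^{2/3}/\eta$,
\[
\dot F=-\tfrac12(BF+FB)+(\text{a term of norm}\prec\delta^{1/2}/\eta).
\]
The homogeneous equation is contractive because $B\ge0$. Since $\int dt/\eta\le\ell$, we conclude that $\|\cE\|\prec\delta^{1/2}$.

\subsection{The matrix $Q$}
By \eqref{drift},
\begin{equation}\label{Qdrift}
\D Q=Q^2+Q_1,\qquad Q_1=2(G\Xi G)\circ G+Q\diag(O(\lambda))Q .
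\end{equation}
The rows of $G\Xi G$ have norm $\lesssim\delta\eta^{-3/2}$. So the symmetric matrix $Q_1$ has absolute row sums, and hence norm, $O(\delta/\eta^2)$. A jump at $y$ gives
\begin{equation}\label{Qjump}
(\Delta Q)f=-2v\,g_y\circ G(g_y\circ f)+v^2(Qf)_y\,g_y\circ g_y .
\end{equation}
Thus $\|\Delta Q\|\lesssim\lambda/\eta$. By \eqref{four},
\[
\J\|(\Delta Q)f\|^2\lesssim\delta\eta^{-2}\sum_y\|g_y\circ f\|^2+\lambda^2\eta^{-1}\|Qf\|^2\lesssim\delta\eta^{-3}\|f\|^2 .
\]
So the martingale part of $Q$ is $\prec\delta^{1/2}/\eta$. The drift of $F:=Q-\Theta^+$ is $\Theta^+F+F\Theta^++O(\delta^{2/3}/\eta^2)$, and $\int\|\Theta^+\|dt\lesssim1$ by \eqref{thplus}. Gronwall's inequality gives $\eta\|F\|\prec\delta^{1/2}$.

\subsection{An improved $\ell^4$ bound}
Let $u=G\psi$ with $\psi\in\cU$, and let $q:=u\circ\bar u$. Then $\|q\|_1\lesssim1/\eta$ and $\|q\|\lesssim\delta\eta^{-1/2}$. By Lemma \ref{diff}(c) and \eqref{PQ},
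\[
\|Pq\|\le\|\Theta e_x\|\,\|q\|_1+\|P-\Theta\|\,\|q\|\lesssim(\Psi+\delta^{4/3})\eta^{-3/2}.
\]
The drift is $\D q=2\Re[(G\Xi u)\circ\bar u]+P\diag(d_y)q$. By \eqref{four}, its first term has norm $\lesssim\delta^{3/2}\eta^{-3/2}$. Hence $\|\D q\|\lesssim\delta'\eta^{-3/2}$.

A jump at $y$ changes $u$ by $-v\,u(y)g_y$. Therefore $\|\Delta q\|\lesssim\lambda\eta^{-1/2}$, and
\[
\J\|\Delta q\|^2\lesssim q^TPq+\lambda^2\|q\|^2/\eta\lesssim\delta'^2/\eta^2 .
\]
At time zero, $\|q\|\lesssim\rho\eta_0^{-1/2}$ by \eqref{Mpsi}. Lemma \ref{freedman} now gives, with overwhelming probability,
\begin{equation}\label{l4}
\|G\psi\|_4^2\prec\delta'\eta^{-1/2}\qquad(\psi\in\cU).
\end{equation}
From here on we also stop the process if \eqref{l4} fails.

\subsection{The diagonal entries}
By \eqref{flat} and \eqref{PQ},
\[
\|(\eta Q)^j\|_{\infty\to\infty}\le\min\bigl((1+C\delta)^j,\sqrt N(1-c)^j\bigr).
\]
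Summing over $j$ gives
\begin{equation}\label{inv}
\|(1-\eta Q)^{-1}\|_{\infty\to\infty}\lesssim\ell .
\end{equation}
Define $\tw:=(1-\eta Q)^{-1}\omega$. Then $\|\tw\|_\infty\lesssim\ell\delta$ and $\|\omega\|_\infty\lesssim\|\tw\|_\infty$. For a jump at $y$,
\begin{equation}\label{DQ}
|\Delta Q_{xx'}|\lesssim|v|\,|G_{xy}G_{yx'}G_{xx'}|+|v|^2P_{xy}P_{yx'},\qquad\eta\sum_{x'}|\Delta Q_{xx'}|\lesssim|v|\,|G_{xy}| .
\end{equation}
In particular the bounds just stated survive a jump. The product rule gives
\begin{align}
(1-\eta Q)\Delta\tw&=\Delta\omega+\eta(\Delta Q)\tw+\eta(\Delta Q)\Delta\tw,\label{wj}\\
(1-\eta Q)\D\tw&=\D\omega-Q\tw+\eta(\D Q)\tw+\eta\J\bigl((\Delta Q)\Delta\tw\bigr).\label{wd}
\end{align}
From \eqref{inv}, \eqref{DQ} and \eqref{wj} we get $\|\Delta\tw\|_\infty\lesssim\ell|v|$.

For a vector $k$ that depends on the jump, write $\|k\|_*^2:=\max_x\J|k(x)|^2$. We bound the three terms on the right of \eqref{wj} in this norm.
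\begin{itemize}
\item Since $\Delta\omega_x=-vG_{xy}^2$, \eqref{l4} gives $\|\Delta\omega\|_*\prec\delta'\eta^{-1/2}$.
\item By \eqref{Qjump} and the symmetry of $G\tw G$, the $x$th entry of $(\Delta Q)\tw$ is $-2v\,(g_x\circ G\tw g_x)(y)+v^2G_{xy}^2(Q\tw)_y$. By \eqref{four}, $\|\eta(\Delta Q)\tw\|_*\lesssim\delta^{1/2}\|\tw\|_\infty\eta^{-1/2}\prec\delta'\eta^{-1/2}$.
\item The $x$th entry of the last term is $O(\ell|v|^2|G_{xy}|)$ by \eqref{DQ}, so its norm is $\lesssim\ell\lambda\eta^{-1/2}$.
\end{itemize}
By \eqref{inv} and Minkowski's inequality, $\|\Delta\tw\|_*\prec\delta'\eta^{-1/2}$. So the martingale part of each entry of $\tw$ is $\prec\delta'$.

In \eqref{wd}, we have $\D\omega=Q\omega+O(\lambda/\eta)$ entrywise, by \eqref{drift}. Also
\[
Q\omega-Q\tw+\eta Q^2\tw=0
\]
by the definition of $\tw$. By \eqref{Qdrift}, the first three terms in \eqref{wd} therefore add up to $O((\lambda+\ell\delta^2)/\eta)$ entrywise. By \eqref{DQ} and Cauchy--Schwarz, the $x$th entry of the last term is
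\[
\lesssim\eta\Bigl(\sum_{y,x'}P_{xy}P_{yx'}\Bigr)^{1/2}\Bigl(\sum_{x'}P_{xx'}\J|\Delta\tw(x')|^2\Bigr)^{1/2}+\frac{\ell\lambda}\eta\prec\frac{\delta'}\eta .
\]
Thus $\|\D\tw\|_\infty\prec\delta'/\eta$, and so $\|\omega\|_\infty\prec\delta'$.

Finally let $\phi,\psi\in\cU$. By \eqref{drift}, the drift of $\phi^TG\psi$ is $\lesssim(\|\omega\|_\infty+\lambda)/\eta\prec\delta'/\eta$. Its jumps are $O(\lambda)$, and
\[
\J|\Delta(\phi^TG\psi)|^2\lesssim\|G\phi\|_4^2\|G\psi\|_4^2\prec\delta'^2/\eta .
\]
Lemma \ref{freedman} gives $\phi^T(G-M)\psi\prec\delta'$. This proves Proposition \ref{boot}, and hence Theorem \ref{local}. \qed

From now on $C_1$ is fixed, and $\ell^{C_1}$ is absorbed into $\prec$.

\section{Proof of Theorem \ref{main}}\label{sec:main}

We assume Theorem \ref{wick} for now. Let $m=m(\zeta(E))$ and $a=\Im m$, so that $a\to\pi\varrho(E)$. For $z=E+w/(Na)$ put
\[
s(w):=\frac{\av{G(z)}-\Re m}a,\qquad\beta_x:=(G(z)O_E)_{xx},\qquad\beta(w):=\av{G(z)O_E}.
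\]
The function $s$ is particle-generated, with particles $Na(E_i-E)$.

\begin{proposition}[Approximate loop equations]\label{loop}
Let $\varphi:\C^k\to\C$ be smooth and bounded, with bounded first and second derivatives. Fix $w,w_1,\dots,w_k\notin\R$, and let $\Phi=\varphi(s(w_1),\dots,s(w_k))$. Then
\begin{equation}\label{loopeq}
\E\Bigl[(s(w)^2+s'(w)+1)\Phi+2\sum_j\bigl(\partial_j\varphi\,R(w,w_j)+\bar\partial_j\varphi\,R(w,\bar w_j)\bigr)\Bigr]=o(1).
\end{equation}
\end{proposition}

\begin{proof}
All quantities below are $O(N^C)$, so we may use Corollary \ref{micro} inside expectations. Write $G=G(z)$ and $M=M(\zeta(E))$. By \eqref{sub},
\[
G-M+G(\lambda V+\lambda^2m+E-z)M=0 .
\]
Take the normalized trace. We have $(z-E)\lambda^{-2}\beta\prec\lambda^2$ and, by Hoeffding's inequality, $\lambda^{-1}\av V\prec\lambda$ with overwhelming probability. Hence, up to an error $\prec\lambda$,
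\begin{equation}\label{id}
a(s-i)+m\beta+\frac1{\lambda N}\sum_xV_x(\beta_x-\beta)\approx0 .
\end{equation}

We multiply by $\Phi$ and use the Taylor expansion
\[
\E V_xF=\E\partial_xF+O(\E\sup_{V_x}|\partial_x^2F|),\qquad\partial_x:=\partial/\partial V_x .
\]
The relevant derivatives are
\[
\partial_x\beta_x=-\lambda G_{xx}\beta_x,\qquad\partial_x\beta=-\frac\lambda N(GO_EG)_{xx},\qquad\partial_xs(w_j)=-\lambda\,\partial_{w_j}G(z_j)_{xx}.
\]
By Corollary \ref{micro} they are $\prec\lambda$, and the second derivatives are $\prec\lambda^2$. These bounds persist when $V_x$ is varied, since that multiplies $Ge_x$ by $1+o(1)$. So the Taylor remainders contribute $\prec\lambda$ to \eqref{id}.

By \eqref{w2}, $\beta\approx\frac i2(s-i)$. By Cauchy's formula, the estimates of Theorem \ref{wick} may be differentiated in $w$ and $w'$. Using \eqref{w4}, the coefficient of $\Phi$ becomes
\begin{align*}
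a(s-i)+m\beta-\frac1N\sum_xG_{xx}\beta_x+\frac1N\av{G^2O_E}&\approx a(s-i)(1-\beta)-a\beta'\\
&\approx-\frac{ia}2(s^2+s'+1).
\end{align*}
By \eqref{w4} and the resolvent identity, the coefficient of $\partial_j\varphi$ is
\[
-\partial_{w_j}\frac1N\sum_x(\beta_x-\beta)G(z_j)_{xx}\approx-2a\,\partial_{w_j}\frac{\beta(w)-\beta(w_j)}{w-w_j}\approx-ia\,R(w,w_j).
\]
The same holds for $\bar\partial_j\varphi$, with $\bar w_j$ in place of $w_j$. All these errors are $\prec\lambda^{c_1}$ in expectation. Dividing by $-ia/2$ proves the claim.
\end{proof}

Put $\sigma:=s(i)$. The integral representation of $s$ shows that $|s(w)|$, $|s'(w)|$ and $|R(w,w')|$ are $O(|\sigma|)$, locally uniformly in $w,w'\notin\R$. Take $w=i$ and $\Phi=\bar\sigma^2/(1+|\sigma|^2)$ in \eqref{loopeq}. This gives
\[
\E\frac{|\sigma|^4}{1+|\sigma|^2}\lesssim1+\E|\sigma|,
\]
and so $\E|\sigma|^2\lesssim1$. By Montel's theorem, the functions $s$ are tight for locally uniform convergence. Along a convergent subsequence the associated measures converge vaguely, and the limit is again particle-generated.

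Let $\chi\geq0$ be a smooth compactly supported cutoff, equal to one near the origin. Take $\Phi$ to be $\chi(\sigma/T)$ times a polynomial in finitely many values of $s$. Then the integrand in \eqref{loopeq} is a bounded continuous function of $s$. So the limit satisfies \eqref{loopeq} for such $\Phi$, with zero on the right.

In the limit, take $w=i$ and $\Phi=\bar\sigma^2|\sigma|^{2k}\chi(\sigma/T)$. After absorbing the term of degree $2k+3$, we obtain
\[
\E|\sigma|^{2k+4}\chi(\sigma/T)\lesssim_k1+\E|\sigma|^{2k+2},
\]
uniformly in $T\geq1$. By induction all moments of $\sigma$ are finite. We may therefore let $T\to\infty$ for any polynomial, and the limit satisfies the hypotheses of Theorem \ref{BH}. Since $a\to\pi\varrho(E)$, Theorem \ref{main} follows. \qed

\section{The proof of Theorem \ref{wick}}\label{sec:wick}

Let $K_0:=\lambda^{-c_2}$, where $c_2>0$ is small, and in particular $K_0\le1/\rho$. Let $K_1:=K_0^{1/20}$. We run the flow of Section \ref{sec:deloc} for $z_1:=E+iK_1/N$, and write $K=K_t:=N\eta_t$. Let $t_0$ be the time at which $K=K_0$. For $t\ge t_0$ we have $\delta^2K\prec1$.

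\subsection{Two tensors}
Write $O=O_E$, $M=M(\zeta(z_1))$ and $\gamma:=\av{MO\bar M}/\av{M\bar M}$. Define
\[
T_2:=\frac{O-\gamma}N,\qquad T_4:=\frac1N\sum_ye_y\otimes e_y\otimes e_y\otimes Oe_y-\frac1{N^2}\bigl(1_{12}O_{34}+1_{13}O_{24}+1_{23}O_{14}\bigr).
\]
The subscripts show on which legs the matrices $1$ and $O$ sit. For $n\in\{2,4\}$ and signs $\pm$, let
\[
\cY:=K^{n/2}(G^\pm\otimes\dots\otimes G^\pm)T_n,\qquad G^+:=G,\quad G^-:=\bar G .
\]
A \emph{pattern of level $j$} consists of a choice of signs and of $j$ disjoint pairs of legs. The other legs are \emph{free}. For a pattern, let $Z$ be the restriction of $\cY$ to the index tuples in which paired legs agree, and let $\nu$ be the average of $|Z|^2$ over these tuples. Let $\nu_j$ be the sum of $\nu$ over all patterns of level $j$, with $\nu_{-1}=\nu_{n/2+1}=0$. Let $S$ be the largest modulus of an entry of $\cY$, over all signs.

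\begin{lemma}\label{tensor}
For $t<\tau$ and every pattern of level $j$,
\begin{equation}\label{ten}
\eta\,\D\nu\le C\Bigl(\delta\nu_j+\delta(K\nu_{j-1}\nu_j)^{1/2}+\delta^2K\nu_{j-1}+\frac{\nu_{j+1}}K+\rho S^2\Bigr).
\end{equation}
If $n=2$, $j=1$ and the two signs are equal, we may add $-c\nu$ to the right side.
\end{lemma}

\begin{proof}
A jump at $y$ replaces $G$ by $(1-vg_ye_y^T)G$. So $|Z|^2$ changes by a sum of terms, in each of which some of its $2n$ legs are \emph{hit}. Hitting a leg with index $x$ replaces that index by $y$, and multiplies by $-vG_{xy}$ or its conjugate.

For any term with at least two hits, the sum over $y$ is $O(S^2/\eta)$ times its coefficient. The coefficient is $1+O(\lambda)$ for two hits, and $O(\lambda)$ for more. Up to $O(\lambda S^2/\eta)$, we may thus keep only the terms with one or two hits, the latter with coefficient one. We suppress the signs, and the indices that play no role.

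\emph{One hit.} Together with $\partial_tG$, this applies $G\Xi$ to one leg, by \eqref{drift}. On a free leg it contributes $O(\delta\nu/\eta)$. On a paired leg,
\[
\Bigl|\sum_yG_{xy}\Xi_y\cY(y,x)\Bigr|^2\lesssim\frac{\delta^2}\eta\sum_y|\cY(y,x)|^2 .
\]
The average of this is $\lesssim\delta^2K\nu_{j-1}/\eta^2$, so the contribution is $O(\delta(K\nu_{j-1}\nu_j)^{1/2}/\eta)$.

\emph{One hit in $Z$ and one in $\bar Z$.} If the same free leg is hit, we get $(1+O(\delta))\nu/\eta$ by \eqref{flat}. If the same paired leg is hit, we get the average of $\sum_yP_{xy}|\cY(y,x)|^2$. By \eqref{flat} this is
\[
\lesssim\delta^2N\nu_{j-1}+r^dS^2\lesssim(\delta^2K\nu_{j-1}+\rho^2S^2)/\eta .
\]
If two different legs are hit, at least one of them paired, we use Cauchy--Schwarz and these two bounds.

If two different free legs are hit, we move each factor $G_{xy}$ onto the other copy of $Z$. By \eqref{ward}, a leg carrying $G\bar G$ is $O(1/\eta)$ times the difference of the same leg with the two signs. What remains is $N^{-1}\eta^{-2}$ times a bounded combination of averaged products of two patterns of level $j+1$. This is $O(\nu_{j+1}/(K\eta))$.

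\emph{Two hits in $Z$} (or two in $\bar Z$). There are four cases.
\begin{itemize}
\item Both legs are free. The argument just given again yields $O(\nu_{j+1}/(K\eta))$.
\item The legs form a pair. Then $P$, $Q$ or $\bar Q$ acts on their common index. Together with the conjugate term, this gives at most $2(1+O(\delta))\nu/\eta$. If the signs are equal, it gives at most $2(1-c)\nu/\eta$, by \eqref{PQ}.
\item One leg is paired, with index $x$, and the other is free, with index $x'$. We get $\sum_yG_{x'y}G_{xy}\cY(y,x,y)$. Using $\|G\|\lesssim1/\eta$ in $x'$ and then \eqref{flat}, its mean square is $\lesssim\eta^{-2}(\delta^2\nu_j+r^dS^2/N)$. Here $r^d/N\le\rho^2$.
\item The legs lie in different pairs. We get $\sum_yG_{xy}G_{x'y}\cY(y,x,y,x')$. Since $\|g_x\circ g_{x'}\|^2\lesssim\delta^2/\eta$, its mean square is $\lesssim\delta^2K\nu_{j-1}/\eta^2$.
\end{itemize}
In the last two cases we finish by Cauchy--Schwarz against $\bar Z$.

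The main terms add up to at most $(n-2j+2j)\nu/\eta$. They are cancelled by the time derivative of the factor $K^n$.
\end{proof}

We write $\E'F_t:=\E[F_t1_{t<\tau}]$. For $F\ge0$, the increments of $\E'F$ are at most those of $\int\E'\D F\,dt$.

\subsection{The initial estimates}
We claim that for both values of $n$,
\begin{equation}\label{init}
S\prec1\quad(t_0\le t<\tau),\qquad\E'\nu_j(t_0)\prec K_0^{-1/3}\quad\text{for all }j .
\end{equation}
We use the following consequence of \eqref{flat}. Each matrix $\eta G^\pm G^\pm$ or $\eta G^\pm OG^\pm$ has entries $O(1)$, and each of its rows and columns has mean square $O(1/K)$.

For $n=2$, this gives $S\lesssim1$ and $\nu_0\lesssim1/K$ at all times before $\tau$. So \eqref{ten} gives $\eta\,\D\nu\le C\delta$ at level one. If the signs differ, then $\nu=0$ at $t=0$, by translation invariance and the choice of $\gamma$. Hence $\E'\nu(t_0)\prec\delta_{t_0}\prec K_0^{-1/2}$. If the signs are equal, the extra term $-c\nu$ gives
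\[
\E'\nu(t_0)\prec(\eta_{t_0}/\eta_0)^c+\delta_{t_0}.
\]
Since $\eta_{t_0}/\eta_0\lesssim K_0\lambda^2\le\lambda$, this suffices when $c_2$ is small.

Now let $n=4$ and $t\ge t_0$. By \eqref{stop}, the rows and columns of $G^\pm O$ obey the last three bounds in \eqref{flat}. By H\"older's inequality, the first term of $T_4$ contributes $\lesssim K^2N^{-1}\delta^2/\eta\prec1$ to each entry of $\cY$. Each of the other three terms contributes a product of two entries of the matrices above. So $S\prec1$.

Such a product has mean square $O(1/K)$, unless $j=2$ and its pairing is that of the pattern. If $j\le1$, some free leg does not carry $O$. On that leg we apply
\[
\Bigl\|\sum_yGe_y\otimes F_y\Bigr\|^2\le\|G\|^2\sum_y\|F_y\|^2
\]
to the first term of $T_4$. Here $\|F_y\|^2\lesssim\eta^{-3}$ if $j=0$, and $\|F_y\|^2\lesssim\delta^2\eta^{-2}$ if $j=1$. This gives $\nu_0+\nu_1\prec1/K$.

If $j=2$, the first term of $T_4$ and the term with the matching pairing combine to give
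\[
Z=K^2N^{-1}P'(1-\Pi)(P'')^T,\qquad P'\in\{P,Q,\bar Q\},\quad P''=G^\pm\circ(G^\pm O).
\]
We have $\|P''\|_F^2\lesssim N\delta^2/\eta$. At time $t_0$, \eqref{stop}, \eqref{thplus}, \eqref{PQ} and Lemma \ref{diff}(c) give
\[
\eta\|P'(1-\Pi)\|\lesssim\delta^{1/3}+K_0\lambda^2\prec K_0^{-1/6}.
\]
So the mean square of this matrix is $\prec K_0^{-1/3}\delta^2K\prec K_0^{-1/3}$. This proves \eqref{init}.

\subsection{Propagation}
For $t\ge t_0$, \eqref{ten} gives, for some constant $C_2$,
\[
\eta\,\D\nu_j\lesssim\ell^{-1}\nu_j+\ell^{C_2}\nu_{j-1}+\nu_{j+1}/K+\ell^{C_2}\rho .
\]
Let $F:=\sum_j\ell^{-(C_2+1)j}\nu_j$. Since $K\gtrsim K_1\ge\ell^{C_2+2}$, we have $\eta\,\D F\lesssim F/\ell+\ell^{C_2}\rho$. By Gronwall's inequality and \eqref{init}, $\E'F(\lambda^2)\prec K_0^{-1/3}$. The event $\tau\le\lambda^2$ contributes negligibly. Thus, for the tensors built from $G_1:=G(z_1)$,
\begin{equation}\label{final}
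\E\nu_j\prec K_0^{-1/3}\quad\text{for all }j .
\end{equation}

\subsection{Passing to the microscopic scale}
Let $z,z'$ be microscopic. By \eqref{resid},
\[
G(z)-G_1=G_1Y_zG_1,\qquad Y_z=\xi+\xi^2G(z),\qquad|\xi|\asymp K_1/N .
\]
By Corollary \ref{micro}, $\|\xi^2G(z)\|_F\prec K_1^2/N$. We contract $\cY$ with $Y_z$, or with $Y_{z'}\otimes Y_z$. Each scalar term $\xi$ pairs two legs and sums over their common index. Each term $\xi^2G$ is estimated by Cauchy--Schwarz.

For symmetric commuting matrices $Y',Y$, the contraction of $T_4$ with $Y'\otimes Y$ is
\[
T_4(Y',Y)=\frac1N\sum_xY'_{xx}(YO)_{xx}-\av{Y'}\av{YO}-\frac2N\av{Y'YO}.
\]
We obtain
\begin{align*}
|\av{(G(z)-G_1)(O-\gamma)}|&\prec\nu_1^{1/2}+K_1\nu_0^{1/2}&&(n=2),\\
|T_4(G(z')-G_1,G(z)-G_1)|&\prec\nu_2^{1/2}+K_1\nu_1^{1/2}+K_1^2\nu_0^{1/2}&&(n=4).
\end{align*}
By \eqref{final}, both are $\prec K_1^2K_0^{-1/6}\le K_1^{-1/2}$ in $L^2$.

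It remains to treat the terms involving $G_1$. By Theorem \ref{local} and translation invariance, the diagonals of $G_1$ and $G_1O$ are constant up to errors $\prec K_1^{-1/2}$. By the resolvent identity and Corollary \ref{micro}, $N^{-1}\av{G_1G(z)O}\prec1/K_1$. Also $N^{-1}\av{G_1^2O}\lesssim1/K_1$. Hence $T_4(G_1,G(z))$, $T_4(G(z'),G_1)$ and $T_4(G_1,G_1)$ are all $\prec K_1^{-1/2}$. By bilinearity this proves \eqref{w4}, with $c_1=c_2/50$.

For \eqref{w2}, let $m$ and $a$ be as in Theorem \ref{wick}. We have $\Im\zeta(E)=\lambda^2a$ and $|\zeta(z_1)-\zeta(E)|\lesssim K_1/N\le\lambda^3$. So the resolvent identity and Lemma \ref{free}(i) give
\[
\av{MO}=O(\lambda^2),\qquad\av{O\bar M}=1+O(\lambda),\qquad\lambda^2\av{M\bar M}=1+O(\lambda).
\]
Therefore
\[
\gamma=\frac{\av{MO}-\av{O\bar M}}{2i\,\Im\zeta(z_1)\,\av{M\bar M}}=\frac i{2a}+O(\lambda).
\]
By Theorem \ref{local}, $\av{G_1(O-\gamma)}=-\gamma m$ up to an error $\prec K_1^{-1/2}$. Adding the estimate above for $G(z)-G_1$ gives \eqref{w2}. This completes the proof of Theorem \ref{wick}, and with it that of Theorem \ref{main}. \qed

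\end{document}
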